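\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[T1]{fontenc}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Ah}{{\mathcal A}}
\newcommand{\Nh}{{\mathcal N}}
\newcommand{\Th}{{\mathcal T}}
\newcommand{\Uh}{{\mathcal U}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\rk}{\mathrm{rk}\,}
\newcommand{\Ker}{\mathrm{Ker}\,}
\newcommand{\Imm}{\mathrm{Im}\,}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\oJ}{\bar{J}}
\newcommand{\tei}{\, | \,}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{constr}[theorem]{Construction}
\newenvironment{proof}{\noindent {\bf Proof}}{\mbox{}\hspace*{\fill}$\Box$\medskip}
\begin{document}
\title{The growth of homology torsion for three-manifolds with arbitrary boundary}
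\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The torsion in the first homology of the finite coverings of a three-manifold is expected to grow at a rate given by hyperbolic volume, c.f. \cite{BV}, \cite{Lu3}, \cite{Le2}. For a compact orientable irreducible three-manifold $M$ whose boundary is empty or consists of tori, L\^e \cite{Le2} has shown that $\vol (M) / 6\pi$ is an upper bound for this rate. The condition on the boundary is essential for his method. It makes the relevant presentation matrix square, and the bound is the logarithm of its Fuglede--Kadison determinant. If $M$ has a boundary component of genus at least two, the matrix is rectangular. Its determinant then measures the product of the torsion with a regulator of positive density, and one has to separate the two factors.

In this note we extend L\^e's bound to manifolds with arbitrary boundary, in the limit over all finite coverings. It turns out that only those pieces of $M$ count which carry a complete hyperbolic metric of {\em finite} volume. In particular the growth rate is determined for all finitely generated Kleinian groups $\Gamma$ of infinite covolume. It is zero: for every $\varepsilon > 0$ there is a subgroup $\Gamma_0$ of finite index such that
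\[
\log |H_1 (\Gamma' , \Z)_{\tors}| \le \varepsilon \, [\Gamma : \Gamma']
\]
holds for all subgroups $\Gamma'$ of finite index in $\Gamma_0$. This applies for example to compact hyperbolic three-manifolds with non-empty totally geodesic boundary, although their doubles are closed hyperbolic manifolds. We obtain the same conclusion for one-relator groups of primitivity rank at least three. See theorem \ref{t:main}.

These groups are virtually mapping tori of free groups, usually of infinite rank, and we prove an estimate for all such mapping tori. There are two steps. Passing to long cyclic coverings, we first show that only one invariant subspace of the $L^2$-homology of the fibre contributes to the growth. We then show that, up to a nilpotent part, this subspace is spanned by the homology of finitely generated invariant subgroups. The second step depends on working with the universal covering.

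For abelian coverings the growth is given by the Mahler measure of the first non-vanishing Alexander polynomial \cite{Le1}. Our invariant subspace is a non-commutative substitute for this polynomial, in the spirit of the higher order Alexander modules of Cochran \cite{Co} and Harvey \cite{Ha}. The closest earlier result for boundaries of higher genus seems to be Fruchter's proof of subexponential growth for books of $I$-bundles \cite{Fr}. Vanishing theorems for groups with many abelian subgroups are proved in \cite{ABFG}, and for polynomially growing free-by-cyclic groups in \cite{AHK}. None of them covers an acylindrical hyperbolic manifold. If the fibre has finite rank, our estimate reduces to the known bound by $L^2$-torsion, c.f. \cite{Cl}, \cite{Le2}.

Two limitations should be pointed out. Our towers have to dominate arbitrarily long cyclic coverings of one fixed finite covering of $M$. This is automatic for towers which are cofinal among all finite coverings, but we do not treat arbitrary Farber sequences, as L\^e does for toral boundary. Secondly, if $M$ has pieces of finite volume we only prove the upper bound.

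\section{A theorem of L\^e}

Let $\Gamma$ be a finitely generated residually finite group. A sequence $(\Gamma_k)$ of subgroups of finite index is called a Farber sequence if for every $\gamma \neq 1$ the proportion of points of $\Gamma / \Gamma_k$ fixed by $\gamma$ tends to zero. It is then also a Farber sequence in every subgroup containing all $\Gamma_k$. We write
\[
\tau (\Gamma ; (\Gamma_k)) = \limsup_{k \to \infty} \frac{\log |H_1 (\Gamma_k , \Z)_{\tors}|}{[\Gamma : \Gamma_k]} \; .
\]
The upper limit over all finite coverings is the number
\[
\tau (\Gamma) = \inf_{\Gamma_0} \; \sup_{\Gamma' \subset \Gamma_0} \frac{\log |H_1 (\Gamma' , \Z)_{\tors}|}{[\Gamma : \Gamma']} \; ,
\]
where $\Gamma_0$ and $\Gamma'$ run over subgroups of finite index. Clearly $\tau (\Gamma_0) = [\Gamma : \Gamma_0] \, \tau (\Gamma)$. For every $\Gamma_0$ we have
\begin{equation} \label{eq:net}
\tau (\Gamma) \le \sup \{ \tau (\Gamma ; (\Gamma_k)) \tei (\Gamma_k) \; \mbox{is a Farber sequence with} \; \Gamma_k \subset \Gamma_0 \} \; .
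\end{equation}
Indeed, choose a chain of normal subgroups $N_k \subset \Gamma_0$ of $\Gamma$ of finite index with trivial intersection. Then every sequence of subgroups $\Gamma_k \subset N_k$ of finite index is a Farber sequence.

Let $M$ be a compact connected orientable irreducible three-manifold. It can be cut along incompressible tori into pieces which are Seifert fibred or have a complete hyperbolic metric on their interior. We denote by $\vol (M)$ the sum of the volumes of those hyperbolic pieces whose volume is finite. A piece with a boundary component of genus at least two contributes nothing. We refer to \cite{AFW} for this and the other standard facts on three-manifolds used below.

\begin{theorem}[L\^e \cite{Le2}] \label{t:le}
If $\partial M$ is empty or a union of tori, then for every Farber sequence in $\pi_1 M$ we have
\[
\tau (\pi_1 M ; (\Gamma_k)) \le \frac{\vol (M)}{6 \pi} \; .
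\]
\end{theorem}

L\^e conjectures that the bound is attained by suitable sequences. It is not attained by all towers, c.f. \cite{Gu}.

\medskip

{\bf Explanation} Let $Q$ be a $g \times g$-matrix over $\Z \Gamma$ which is injective on $\ell^2 (\Gamma)^g$. Let $\mu$ be the spectral measure of $Q^* Q$ with respect to the von Neumann trace. It has total mass $g$ and no atom at zero. The Fuglede--Kadison determinant of $Q$ is defined by
\[
\log \det Q = \frac{1}{2} \int \log \lambda \; d\mu (\lambda) \; .
\]
It does not change if $\Gamma$ is replaced by a larger group. The $L^2$-torsion $\rho^{(2)}$ is an alternating sum of logarithms of such determinants \cite{Lu2}. If $M$ is as in theorem \ref{t:le} with infinite fundamental group, then by L\"uck and Schick \cite{LS} we have
\begin{equation} \label{eq:ls}
- \rho^{(2)} (\pi_1 M) = \frac{\vol (M)}{6 \pi} \; .
\end{equation}
The link with torsion in homology is the following estimate. The argument is that of \cite{Lu1} and \cite{Le2}.

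\begin{prop} \label{p:det}
Let $E$ be the right $\Z\Gamma$-module obtained from $\Z\Gamma^g$ by dividing by the columns of a finite matrix $R$. Let $Q$ be a square matrix formed from $g$ columns of $R$, and assume that $Q$ is injective on $\ell^2 (\Gamma)^g$. Then for every Farber sequence we have
\[
\limsup_{k \to \infty} \frac{\log |(E \otimes_{\Z\Gamma} \Z [\Gamma / \Gamma_k])_{\tors}|}{[\Gamma : \Gamma_k]} \le \log \det Q \; .
\]
In particular $\det Q \ge 1$.
\end{prop}

\begin{proof}
Let $d_k = [\Gamma : \Gamma_k]$ and let $R_k$ and $Q_k$ be the integer matrices with $g d_k$ rows induced by $R$ and $Q$. The columns of the $R_k$ have euclidean length at most some constant $c \ge 1$. By the Farber condition the moments of the spectral measures of $Q^*_k Q_k$, divided by $d_k$, converge to those of $\mu$. The supports are bounded, so the measures converge weakly. Since $\mu (\{ 0 \}) = 0$, the corank $\nu_k$ of $Q_k$ is $o (d_k)$.

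Let $\det' Q_k$ be the product of the non-zero singular values of $Q_k$. It is the product of the covolumes of the lattices $\Ker Q_k$ and $\Imm Q_k$ in their real spans. Every sublattice of $\Z^{g d_k}$ has covolume at least one. Hence $\Imm Q_k$ has covolume at most $\det' Q_k$. Adjoining at most $\nu_k$ columns of $R_k$, we get a sublattice of finite index in $\Imm R_k$ of covolume at most $c^{\nu_k} \det' Q_k$. This number therefore bounds the index of $\Imm R_k$ in its saturation, which is the order of the torsion group in question. Finally, for $\eta > 0$ we have
\[
({\det}' Q_k)^2 \le \eta^{-\nu_k} \det (Q^*_k Q_k + \eta) \; .
\]
Thus the upper limit is at most $\frac{1}{2} \int \log (\lambda + \eta) \, d\mu (\lambda)$. Now let $\eta$ tend to zero.
\end{proof}

\section{Partial mapping tori} \label{s:3}

Let $F = A * B$ be a free group of finite rank, decomposed into two free factors, and let $\theta : A \to F$ be an injective homomorphism. We call the HNN-extension
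\begin{equation} \label{eq:hnn}
\Gamma = \langle F , t \tei t^{-1} a t = \theta (a) \; \mbox{for} \; a \in A \rangle
\end{equation}
a partial mapping torus. Let $\psi : \Gamma \to \Z$ be the homomorphism with $\psi (F) = 0$ and $\psi (t) = 1$. We set $K = \Ker \psi$ and $\Gamma (m) = \psi^{-1} (m \Z)$.

Our interest in these groups comes from the following known results. A group is called free-by-cyclic if it has the form $K \rtimes \Z$ with $K$ free of arbitrary rank.
\begin{itemize}
\item Every finitely generated free-by-cyclic group $K \rtimes \Z$ has a presentation \eqref{eq:hnn} with $\Ker \psi = K$. This is due to Feighn and Handel \cite{FH}, who prove it more generally for mapping tori of injective endomorphisms.
\item Finitely generated free-by-cyclic groups are residually finite \cite{Ba}.
\item A finitely generated three-manifold group of cohomological dimension at most two is virtually free-by-cyclic, unless it is trivial. Kielak and Linton \cite{KL2} deduce this from the virtual fibring theorems.
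\end{itemize}

Write $F_n = t^n F t^{-n}$, and similarly $A_n$ and $B_n$. Then $A_n \subset F_n \cap F_{n+1}$, and $K$ is the amalgam of the $F_n$ along the $A_n$. For $n \ge 0$ let $G_n$ be the group generated by $F_0 , \ldots , F_n$. We have
\begin{equation} \label{eq:window}
G_{n+1} = G_n *_{A_n} F_{n+1} \quad \mbox{and} \quad G_n = B_0 * \ldots * B_{n-1} * F_n \; .
\end{equation}
In particular $F_n$ and $A_n$ are free factors of the free group $G_n$. Every finite subset of $K$ lies in some $t^{-n} G_{2n} t^n$, so that $K$ is locally free.

A free factor system of a free group $G$ of finite rank is a set of conjugacy classes of non-trivial subgroups with representatives $P_1 , \ldots , P_s$ such that $P_1 * \ldots * P_s$ is a free factor of $G$. It may be empty. It is malnormal: if $P_i \cap \gamma P_j \gamma^{-1} \neq 1$ for some $\gamma \in G$, then $i = j$ and $\gamma \in P_i$. By Kurosh's theorem, the non-trivial intersections of a finitely generated subgroup $H$ with the conjugates of the $P_i$ form a free factor system of $H$. We write $\Ah' \le \Ah$ if every member of $\Ah'$ is conjugate to a subgroup of a member of $\Ah$. If moreover $\Ah' \neq \Ah$, then $\sum (2 \, \rk P_i - 1)$ is strictly smaller for $\Ah'$ than for $\Ah$. Hence descending sequences become stationary.

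The next construction is familiar from the study of free group endomorphisms, c.f. \cite{Mu}. Subgroups of the kind it produces are the peripheral subgroups in Linton's work \cite{Lt2} on relative hyperbolicity.

\begin{constr} \label{c:H}
Let $\Ah_0$ consist of $A$, or be empty if $A = 1$. Let $\Ah_{n+1}$ consist of the $A$-conjugacy classes of the non-trivial groups
\[
\theta^{-1} (f P f^{-1}) \quad \mbox{for} \; f \in F \; \mbox{and} \; P \in \Ah_n \; .
\]
By induction these are free factor systems of $A$ with $\Ah_{n+1} \le \Ah_n$. Let $P_1 , \ldots , P_s$ represent their stationary value $\Ah_{\infty}$. There are a self map $\sigma$ of $\{ 1 , \ldots , s \}$ and elements $t_i \in t F$ with
\begin{equation} \label{eq:ti}
t^{-1}_i P_i t_i \subset P_{\sigma (i)} \; .
\end{equation}
Let $I$ contain one index from every periodic orbit of $\sigma$. For $i \in I$ of period $l$ set
\[
s_i = t_i t_{\sigma (i)} \cdots t_{\sigma^{l-1} (i)} \quad \mbox{and} \quad \Lambda_i = \langle P_i , s_i \rangle \; .
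\]
Finally define
\[
v = - \sum_{i \in I} \rho^{(2)} (\Lambda_i) \; .
\]
\end{constr}

Since $s^{-1}_i P_i s_i \subset P_i$ and $\psi (s_i) = l \neq 0$, the group $\Lambda_i$ is the mapping torus of an injective endomorphism of the free group $P_i$ of finite rank. Let $J_i$ be the Fox Jacobian of this endomorphism. The mapping torus of a rose is a classifying space for $\Lambda_i$, and $\det (1 - s_i) = 1$. This gives the usual formula, c.f. \cite{Lu2} \S\,7.4 or \cite{Cl}:
\begin{equation} \label{eq:rho}
- \rho^{(2)} (\Lambda_i) = \log \det (1 - s_i J_i) \; .
\end{equation}

We will need two properties of the construction.

\begin{prop} \label{p:conj}
Let $n \ge N \ge 0$, and let $Z \neq 1$ be a subgroup of $G_N$ which is conjugate in $G_n$ to a subgroup of $A_n$. Then $Z$ is conjugate in $G_N$ to a subgroup of $t^N P t^{-N}$ for some $P \in \Ah_{n-N}$.
\end{prop}

\begin{proof}
We show for $j = n , n-1 , \ldots , N$ that $Z$ is conjugate in $G_j$ to a subgroup of $t^j P t^{-j}$ for some $P \in \Ah_{n-j}$. For $j = n$ this is the assumption. Suppose that it holds for $j+1$, with $P \in \Ah_{n-j-1}$. Then $Z$ fixes two different vertices in the Bass--Serre tree of $G_j *_{A_j} F_{j+1}$, one of which is the vertex of $G_j$. After conjugating in $G_j$ we may therefore assume that $Z \subset A_j \subset F_{j+1}$. The free factor $F_{j+1}$ is malnormal in $G_{j+1}$. Hence an element conjugating $Z$ into $t^{j+1} P t^{-j-1}$ lies in $F_{j+1}$. For some $f \in F$ we thus have
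\[
t^{-j} Z t^j \subset A \cap t f P f^{-1} t^{-1} = \theta^{-1} (f P f^{-1}) \; ,
\]
and the last group belongs to $\Ah_{n-j}$.
\end{proof}

\begin{prop} \label{p:mal}
Assume that $K$ is free. Then $\Lambda_i = P_i \rtimes \langle s_i \rangle$. If $i,j \in I$ and $\gamma \in \Gamma$ satisfy $\Lambda_i \cap \gamma \Lambda_j \gamma^{-1} \cap K \neq 1$, then $i = j$ and $\gamma \in \Lambda_i$.
\end{prop}

\begin{proof}
In a free group an ascending chain of subgroups of bounded rank is stationary \cite{Ta}. Applying this to the chain $s^n_i P_i s^{-n}_i$ we see that $s_i$ normalizes $P_i$. Hence $\Lambda_i \cap K = P_i$, and \eqref{eq:ti} is an equality for all periodic indices.

It follows that for periodic $i$ the group $P_i$ is conjugate in $G_n$ to $t^n P_{\sigma^n (i)} t^{-n}$. The map $\sigma$ permutes the periodic indices. So the latter groups represent a free factor system of $A_n$, and hence of $t^{-n} G_{2n} t^n$. As $n$ is arbitrary, the $P_i$ with periodic $i$ form a malnormal family in $K$.

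Now let $P_i \cap \gamma P_j \gamma^{-1} \neq 1$ and $n = \psi (\gamma)$. The group $\gamma P_j \gamma^{-1}$ is conjugate in $K$ to $P_{\sigma^{-n} (j)}$. Thus $i = \sigma^{-n} (j)$. This forces $i = j$, and the period $l$ divides $n$. By malnormality the element $\gamma s^{-n/l}_i$ of $K$ lies in $P_i$.
\end{proof}

We end this section with the linear algebra attached to $\Gamma$, which from now on is assumed to be residually finite. Let $\Uh (\Gamma)$ be the algebra of operators affiliated to the von Neumann algebra $\Nh (\Gamma)$. For a subgroup $H$ let $D (H) \subset \Uh (H) \subset \Uh (\Gamma)$ be the division closure of $\Q H$, and set $D = D (\Gamma)$. Since $\Gamma$ is an extension of $\Z$ by a locally free group, Linnell's theorem \cite{Lin} shows that $D$ and all $D(H)$ are skew fields. A square matrix over $\Z\Gamma$ is invertible over $D$ if and only if it is injective on $\ell^2$, c.f. \cite{Lu2} Ch.\,10.

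The determinant extends to homomorphisms
\[
\det : \mathrm{GL}_n (D) \longrightarrow \R^*_+
\]
which are compatible with stabilization. To see this, recall from \cite{HS} \S\,2 that the affiliated operators $T$ for which $\log^+ |T|$ has finite trace form an algebra on which $\det$ is multiplicative. This algebra contains $T^{-1}$ along with $T$ if $\det T > 0$. Every element of $D$ is an entry of the inverse of a matrix over $\Z\Gamma$. By the last assertion of proposition \ref{p:det}, the algebra therefore contains $D$.

Elementary matrices are stably commutators. So $\det$ is defined for automorphisms of finite dimensional $D$-vector spaces, it is multiplicative in short exact sequences, and it is $1$ on unipotent automorphisms. This way of computing $L^2$-torsion follows Friedl and L\"uck \cite{FL}.

For a free subgroup $H$ of $\Gamma$ with augmentation ideal $I_H \subset \Z H$ set
\[
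C (H) = D \otimes_{\Z H} I_H \; , \quad \mbox{so that} \quad H_1 (H , D) = \Ker (C (H) \longrightarrow D) \; .
\]
These are left $D$-vector spaces. If $x$ runs over a basis of $H$, the elements $1 \otimes (x-1)$ form a basis of $C (H)$. If $H$ is a free factor of $H'$, we may view $H_1 (H,D)$ as a subspace of $H_1 (H' , D)$. For $\gamma \in \Gamma$ there is the $D$-linear isomorphism
\[
c_{\gamma} : C (H) \longrightarrow C (\gamma H \gamma^{-1}) \; , \quad d \otimes x \longmapsto d \gamma^{-1} \otimes \gamma x \gamma^{-1} \; ,
\]
which maps cycles to cycles. For $\gamma \in H$ we have $c_{\gamma} (d \otimes x) = d \otimes x + dx \otimes (\gamma^{-1} - 1)$. Hence
\begin{equation} \label{eq:inner}
c_{\gamma} = \mathrm{id} \quad \mbox{on} \; H_1 (H,D) \quad \mbox{for} \; \gamma \in H \; .
\end{equation}

The following proposition turns a linear condition on a cycle into a condition on its support. It rests on the linear independence of cosets over $D(H)$. This property goes back to Linnell and has been used to great effect in \cite{JL}.

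\begin{prop} \label{p:supp}
Let $H \subset G$ be finitely generated free subgroups of $\Gamma$, and let $A'$ be a free factor of $G$. Let $z \in H_1 (H , D(H))$ be a class whose image in $H_1 (G,D)$ lies in $H_1 (A' , D)$. Then in $H_1 (H,D)$ the class $z$ lies in the sum of the images of the spaces
\[
H_1 (H \cap \gamma A' \gamma^{-1} , D) \quad \mbox{for} \; \gamma \in G \; .
\]
\end{prop}

\begin{proof}
We first recall why elements $\gamma_1 , \ldots , \gamma_r$ in different cosets $H \gamma_i$ are left linearly independent over $D (H)$. Let $\sum d_i \gamma_i = 0$. The ring $\Uh (H)$ is the Ore localization of $\Nh (H)$. So there is a unit $u$ of $\Uh (H)$ with $u d_i \in \Nh (H)$ for all $i$. The elements $u d_i \gamma_i$ are pairwise orthogonal in $\ell^2 (\Gamma)$, and hence all of them vanish.

Extend a basis of $A'$ to a basis of $G$ and let $\Th$ be the Cayley tree. For a basis element $x$ let $e_x$ be the edge from $1$ to $x$. Since $H$ acts freely on $\Th$, the class $z$ is given by a cycle
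\[
z = \sum_x \sum_{\gamma} d_{x,\gamma} \otimes \gamma e_x \quad \mbox{in} \quad D(H) \otimes_{\Z H} C_1 (\Th) \; .
\]
Here $\gamma$ runs over representatives for $H \backslash G$, and the sum is finite. The image of $z$ in $D \otimes_{\Z G} C_1 (\Th) = C (G)$ has the coordinates $\sum_{\gamma} d_{x,\gamma} \gamma$. By assumption they vanish for $x \notin A'$. Thus $d_{x,\gamma} = 0$ for these $x$ and all $\gamma$. Consequently $z$ is a cycle on the forest formed by the $G$-translates of the Cayley tree of $A'$. The stabilizers in $H$ of the components of this forest are the groups $H \cap \gamma A' \gamma^{-1}$, and the assertion follows.
\end{proof}

\section{The bound for arbitrary boundary}

We keep the notation of section \ref{s:3}. In particular $v$ is the number defined in construction \ref{c:H}.

\begin{theorem} \label{t:pmt}
Let $\Gamma$ be a residually finite partial mapping torus, and let $g$ be the rank of $A$. Then the following assertions hold:\\[0.2cm]
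{\bf a} There is a constant $C$ such that for all $m > g$ and all Farber sequences with $\Gamma_k \subset \Gamma (m)$ we have
\[
\tau (\Gamma ; (\Gamma_k)) \le v + \frac{C}{m} \; .
\]
{\bf b} For every decreasing Farber sequence with $[\Z : \psi (\Gamma_k)] \to \infty$ we have $\tau (\Gamma ; (\Gamma_k)) \le v$.\\[0.2cm]
{\bf c} $\tau (\Gamma) \le v$.
\end{theorem}

\begin{proof}
Assertions {\bf b} and {\bf c} follow from {\bf a} and \eqref{eq:net}. If $g = 0$ then $\Gamma$ is free and there is nothing to prove. So let $g \ge 1$.

Choose bases of $A$ and $B$. Let $X$ be the two-complex of the presentation \eqref{eq:hnn}, with one relator $a \, (t \theta (a) t^{-1})^{-1}$ for each basis element $a$ of $A$. After multiplying the columns belonging to $B$ by $-t^{-1}$ on the right, the Fox matrix takes the form $(1 - J \tei L)$, where
\[
J = \Big( t \, \frac{\partial \theta (a)}{\partial a'} \Big)_{a,a'} \quad \mbox{and} \quad L = \Big( t \, \frac{\partial \theta (a)}{\partial b} \, t^{-1} \; \Big| \; a-1 \Big)_{a,b} \; .
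\]
Here $a,a'$ run over the basis of $A$ and $b$ runs over the basis of $B$. The last column belongs to the generator $t$. For the grading of $\Z\Gamma$ by $\psi$, the entries of $J$ have degree one and those of $L$ have degree zero.

Let $E$ be the quotient of the right module $\Z\Gamma^g$ by the columns of $(1-J \tei L)$. If $X_k$ is the covering of $X$ belonging to $\Gamma_k$, then $H^2 (X_k , \Z) = E \otimes_{\Z\Gamma} \Z [\Gamma / \Gamma_k]$. The universal coefficient theorem gives
\begin{equation} \label{eq:uct}
H_1 (\Gamma_k , \Z)_{\tors} \cong (E \otimes_{\Z \Gamma (m)} \Z [\Gamma (m) / \Gamma_k])_{\tors} \; .
\end{equation}

We now present $E$ over $\Z\Gamma (m)$ with only $g$ generators. Decompose
\[
\Z\Gamma^g = M_0 \oplus \ldots \oplus M_{m-1}
\]
according to the degree modulo $m$, so that $M_0 = \Z\Gamma (m)^g$. The relations $x = Jx$ for $x \in M_i$ with $0 < i < m$ eliminate these summands. They identify $x \in M_i$ with $J^{m-i} x \in M_0$. Rewriting the remaining relations, we find that $E$ is the quotient of $\Z\Gamma (m)^g$ by the columns of
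\begin{equation} \label{eq:Rm}
R_m = ( 1 - J^m \tei L_0 \tei L_1 \tei \ldots \tei L_{m-1} ) \; , \quad \mbox{where} \; L_n = J^n L t^{-n} \; .
\end{equation}
The matrices $J t^{-1}$ and $L$ have entries in $\Z G_1$. Hence $L_n$ has entries in $\Z G_{n+1} \subset \Z K$.

Let $U \subset D^g$ be the right $D$-vector space spanned by the columns of all $L_n$ with $n \ge 0$. It is the smallest $J$-invariant subspace containing the columns of $L$. So it is already spanned by the columns of $L_0 , \ldots , L_{g-1}$. Let $Q'$ be a matrix formed from some of these columns which are a basis of $U$. Complete it by a matrix $Q''$ of standard basis vectors to a matrix
\[
Q = (Q' \tei Q'') \in \mathrm{GL}_g (D) \; .
\]
The entries of $Q$ lie in $\Z G_g$, and $Q$ does not depend on $m$. We have
\[
Q^{-1} J Q = \begin{pmatrix} * & * \\ 0 & \oJ \end{pmatrix} \; ,
\]
where $\oJ$ describes the action of $J$ on $D^g / U$. For $m > g$ the square matrix
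\[
Q_m = (Q' \tei (1 - J^m) Q'') = Q \begin{pmatrix} 1 & * \\ 0 & 1 - \oJ^m \end{pmatrix}
\]
is formed from columns of $R_m$.

For $\zeta \in \C$ with $|\zeta| = 1$, the map $\gamma \mapsto \zeta^{\psi (\gamma)} \gamma$ extends to a trace preserving automorphism of $\Nh (\Gamma)$ and then to $\Uh (\Gamma)$. It fixes $Q$ and multiplies $J$ and $\oJ$ by $\zeta$. The kernels of the operators $1 - \zeta J$ on $\ell^2 (\Gamma)^g$ thus have the same von Neumann dimension. They are linearly independent and there are infinitely many of them, so they vanish. It follows that $1 - J$ and $1 - J^m = \prod_{\zeta^m = 1} (1 - \zeta J)$ are invertible over $D$. Hence so are $1 - \oJ$, $1 - \oJ^m$ and $Q_m$. The same automorphisms give
\[
\det Q_m = \det Q \prod_{\zeta^m = 1} \det (1 - \zeta \oJ) = \det Q \cdot \det (1 - \oJ)^m \; .
\]
We apply proposition \ref{p:det} to the group $\Gamma (m)$ and the matrices $R_m$ and $Q_m$. Together with \eqref{eq:uct} this yields
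\begin{equation} \label{eq:first}
\tau (\Gamma ; (\Gamma_k)) \le \log \det (1 - \oJ) + \frac{\log \det Q}{m} \; .
\end{equation}

It remains to show that $\log \det (1 - \oJ) = v$. Identify the space of row vectors $D^g$ with $C (A)$ and consider the left $D$-vector space
\[
V = \{ z \in C (A) \tei z J^n L = 0 \; \mbox{for all} \; n \ge 0 \} = \{ z \in C (A) \tei z Q' = 0 \} \; .
\]
The last $g - \dim U$ rows of $Q^{-1}$ form a basis of $V$. Their entries lie in $D (G_g)$. In this basis the endomorphism $z \mapsto zJ$ of $V$ has the matrix $\oJ$.

Let $\Theta : C (A) \to C (F)$ be the map induced by $c_{t^{-1}}$. It sends $d \otimes x$ to $dt \otimes \theta (x)$. The equation $zL = 0$ says that $z$ is a cycle and that $\Theta z$ lies in $C (A)$. In this case $\Theta z = zJ$. Thus $V$ is the largest subspace of $H_1 (A,D)$ with $\Theta V \subset V$, and
\begin{equation} \label{eq:detV}
\det (1 - \oJ) = \det (1 - \Theta \tei V) \; .
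\end{equation}
The free factor system $\Ah_{\infty}$ gives a subspace
\[
W = W_1 \oplus \ldots \oplus W_s \subset H_1 (A,D) \; , \quad \mbox{where} \; W_i = H_1 (P_i , D) \; .
\]
By \eqref{eq:ti}, and by \eqref{eq:inner} for the group $F$, the restriction of $\Theta$ to $W_i$ is the map $W_i \to W_{\sigma (i)}$ induced by $c_{t^{-1}_i}$. In particular $W \subset V$.

\medskip

{\bf Claim:}
\begin{equation} \label{eq:claim}
\Theta^g V \subset W \; .
\end{equation}

\begin{proof}
Let $z$ be one of the above basis vectors of $V$. For $n \ge 0$ set
\[
z_n = c_{t^n} (\Theta^n z) \in H_1 (A_n , D) \; .
\]
By the definition of $\Theta$, the classes $z_n$ and $z_{n+1}$ have the same image in $H_1 (F_{n+1} , D)$. Hence $z$ and $z_n$ have the same image in $H_1 (G_n , D)$.

The coordinates of $z$ lie in $D (G_g)$, so that $z$ defines a class in $H_1 (G_g , D (G_g))$. Note that the group $G_g$ is fixed, whereas $n$ is arbitrary. Choose $n \ge g$ so large that $\Ah_{n-g} = \Ah_{\infty}$. By \eqref{eq:window} we may apply proposition \ref{p:supp} with $H = G_g$, $G = G_n$ and $A' = A_n$. It shows that in $H_1 (G_g , D)$ the class of $z$ is a sum of classes coming from non-trivial groups of the form $G_g \cap \gamma A_n \gamma^{-1}$ with $\gamma \in G_n$. By proposition \ref{p:conj} each of these groups is conjugate in $G_g$ to a subgroup of some $t^g P_i t^{-g}$. Using \eqref{eq:inner} for the group $G_g$, we conclude that the image of $z_g$ in $H_1 (G_g , D)$ lies in the image of $c_{t^g} (W)$.

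Both $z_g$ and $c_{t^g} (W)$ lie in $H_1 (A_g , D)$. This space injects into $H_1 (G_g , D)$ because $A_g$ is a free factor of $G_g$. Hence $z_g \in c_{t^g} (W)$, which means that $\Theta^g z \in W$.
\end{proof}

Let $W' \subset W$ be the sum of the $W_i$ with periodic index $i$. By the claim $\Theta$ is nilpotent on $V / W'$, so that
\[
\det (1 - \Theta \tei V) = \det (1 - \Theta \tei W') \; .
\]
The right hand side is a product over the periodic orbits of $\sigma$. Consider the orbit of $i \in I$, of length $l$. The map $\Theta$ permutes the corresponding $l$ summands cyclically. By elementary block operations the factor of this orbit is therefore $\det (1 - \Theta^l \tei W_i)$. On $W_i$ the map $\Theta^l$ is induced by $c_{s^{-1}_i}$. Since $P_i \neq 1$, we have an exact sequence
\[
0 \longrightarrow W_i \longrightarrow C (P_i) \longrightarrow D \longrightarrow 0 \; .
\]
On the middle term $c_{s^{-1}_i}$ induces the endomorphism with matrix $s_i J_i$. On the last term it induces right multiplication by $s_i$. With \eqref{eq:rho} and \eqref{eq:detV} we obtain
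\[
\log \det (1 - \oJ) = \sum_{i \in I} \log \frac{\det (1 - s_i J_i)}{\det (1 - s_i)} = - \sum_{i \in I} \rho^{(2)} (\Lambda_i) = v \; .
\]
Inserting this into \eqref{eq:first} we get part {\bf a} with $C = \log \det Q$.
\end{proof}

We can now prove the results announced in the introduction. Recall that the primitivity rank of an element $w \neq 1$ of a free group is the least rank of a subgroup which contains $w$ as a non-primitive element. It is $\infty$ if there is no such subgroup.

\begin{theorem} \label{t:main}
{\bf a} For every compact connected orientable irreducible three-manifold $M$, with no condition on the boundary, we have
\[
\tau (\pi_1 M) \le \frac{\vol (M)}{6 \pi} \; .
\]
{\bf b} Let $\Pi$ be a finitely generated virtually free-by-cyclic group. Assume that $\Pi$ has no subgroup $P \rtimes \Z$ with $P$ free of finite rank at least two. Then $\tau (\Pi) = 0$.\\[0.2cm]
{\bf c} For every finitely generated discrete subgroup $\Pi$ of $\PSL_2 (\C)$ of infinite covolume we have $\tau (\Pi) = 0$.\\[0.2cm]
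{\bf d} For every one-relator group $\Pi = \langle x_1 , \ldots , x_n \tei w \rangle$ with $w$ of primitivity rank at least three we have $\tau (\Pi) = 0$.
\end{theorem}

\begin{proof}
We will use two standard facts. By a lattice we mean here the fundamental group of an orientable complete hyperbolic three-manifold of finite volume.
\begin{itemize}
\item[(i)] A finitely generated torsion free non-abelian discrete subgroup of $\PSL_2 (\C)$ with Euler characteristic zero has finite covolume. Indeed, the boundary of an aspherical compact core consists of incompressible tori, and these bound cusps.
\item[(ii)] A lattice which acts on a tree without inversions and with abelian edge stabilizers fixes a unique vertex. Without a fixed vertex its manifold would contain an essential sphere, disc, annulus or torus. Uniqueness holds because a lattice is not abelian.
\end{itemize}

For {\bf a} we may assume by theorem \ref{t:le} and \eqref{eq:net} that $\partial M \neq \emptyset$. We may also assume that $\pi_1 M \neq 1$. Then $M$ is aspherical and $\pi_1 M$ has cohomological dimension at most two. We may pass to a finite covering with the lifted torus decomposition, since this multiplies both sides of the inequality by the degree. By the results quoted in section \ref{s:3} we can thus assume that $\Gamma = \pi_1 M$ is a residually finite partial mapping torus with $K$ free. By theorem \ref{t:pmt} it suffices to show that $v \le \vol (M) / 6\pi$.

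For $i \in I$ let $N_i$ be an irreducible compact core of the covering of $M$ with fundamental group $\Lambda_i$. It is aspherical of Euler characteristic zero, so its boundary consists of tori. By \eqref{eq:ls} we have
\[
v = \sum_{i \in I} \frac{\vol (N_i)}{6 \pi} \; .
\]
Let $\Delta \subset \Lambda_i$ be the fundamental group of a hyperbolic piece of $N_i$. By (ii) it is contained in a conjugate $\Delta'$ of the fundamental group of a piece of $M$. This piece is not Seifert fibred, since $\Delta'$ would then virtually be the product of a free group with $\Z$. So the piece is hyperbolic. By (i) it has finite volume and $\Delta$ has finite index in $\Delta'$.

For $\gamma \in \Delta'$ the group $\Delta \cap \gamma \Delta \gamma^{-1}$ is not abelian, and therefore meets $K$ non-trivially. Proposition \ref{p:mal} gives $\gamma \in \Lambda_i$. Hence $\Delta' \subset \Lambda_i$. Applying (ii) to the tree of the torus decomposition of $N_i$ we find that $\Delta = \Delta'$. By Mostow rigidity the two pieces have the same volume.

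Suppose that hyperbolic pieces of $N_i$ and $N_j$ lead in this way to the same piece of $M$. Then their groups are conjugate by some $\gamma \in \Gamma$. By proposition \ref{p:mal} we have $i = j$ and $\gamma \in \Lambda_i$, so that the two pieces coincide. It follows that $\sum \vol (N_i) \le \vol (M)$, and {\bf a} is proved.

For {\bf b} we pass to a subgroup $\Gamma$ of finite index which is a partial mapping torus with $K$ free. By proposition \ref{p:mal} and the hypothesis, the groups $P_i$ with $i \in I$ are infinite cyclic and normalized by $s_i$. Then $s_i J_i = \pm \gamma$ for an element $\gamma$ of infinite order, and $\det (1 \mp \gamma) = 1$. Hence $v = 0$, and theorem \ref{t:pmt} applies.

In {\bf c} we may assume by Selberg's lemma that $\Pi$ is torsion free, and also that $\Pi \neq 1$. It is then the fundamental group of an open aspherical three-manifold, and hence virtually free-by-cyclic. A subgroup $P \rtimes \Z$ as in {\bf b} would have finite covolume by (i), which is impossible. So {\bf c} follows from {\bf b}.

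For {\bf d} we may assume that $\Pi$ is not free. It has cohomological dimension two and its second $L^2$-Betti number vanishes \cite{DL}. By Linton's theorem \cite{Lt1} it is hyperbolic and virtually compact special. Kielak and Linton \cite{KL1} have shown that groups with these properties are virtually free-by-cyclic. Louder and Wilton \cite{LW} prove that the presentation complex of $\Pi$ has negative immersions. In particular, a finite connected complex $Y$ immersed in it has $\chi (Y) < 0$ or free fundamental group. By folding, every finitely presented subgroup of $\Pi$ is the fundamental group of such a complex $Y$, c.f. \cite{LW}. For a subgroup $P \rtimes \Z$ as in {\bf b} we would have $\chi (Y) \ge \chi (P \rtimes \Z) = 0$, although $P \rtimes \Z$ is not free. Hence there is no such subgroup, and {\bf b} applies again.
\end{proof}

\begin{remark}
In each case the stated bound holds along every chain of subgroups of finite index which is cofinal among all such subgroups. By theorem \ref{t:pmt} {\bf b} much less is needed. It suffices to fix one free-by-cyclic subgroup $K \rtimes \Z$ of finite index, and to take any decreasing Farber sequence in it whose images in $\Z$ have unbounded index.
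\end{remark}

\end{document}
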